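\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{exintro}{Example}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Fqt}{\FF_q(\!(t)\!)}
\newcommand{\sK}{{}^*\!K}
\newcommand{\sO}{{}^*\cO}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\lct}{lct}

\begin{document}

\title[Preparation and point counting]{Preparation and point counting in
subanalytic geometry of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pila--Wilkie counting theorem is known for subanalytic sets over $p$-adic
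fields, and over $\Fqt$ when the characteristic is large compared with the set.
We prove it over $\Fqt$ for every $q$, uniformly in families. Our main tool is a
preparation theorem which holds over every non-archimedean local field and does
not use resolution of singularities. Up to an error of order $k$, any integral
restricted power series becomes a monomial times a unit on each of $q^{o(k)}$
analytic boxes partitioning the unit ball, and the bound does not depend on the
series. This also yields analytic parametrizations of Yomdin type, an upper bound
of Lang--Weil type for jet schemes, and, for polynomials $f$ over $\FF_q$, the
integrability of $|f|^{-s}$ up to the log canonical threshold.
\end{abstract}

\maketitle

\section*{Introduction}

Most of what is known about the metric geometry of $p$-adic sets comes from cell
decomposition or from resolution of singularities. Neither tool is available in
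general over $\Fqt$. Results are usually transferred from characteristic zero,
and this leaves out finitely many primes, which depend on the set under study.
Many applications, however, take place at a given precision $q^{-k}$ and
tolerate a loss of a factor $q^{\varepsilon k}$. We show that, with this loss, an
analytic function can be made monomial in every characteristic. One consequence
is the following counting theorem.

\begin{thmintro}\label{thm1}
Let $q$ be any prime power, let $X\subset\FF_q[[t]]^n$ be subanalytic, and let
$X^{\alg}$ be the union of the Nash arcs contained in $X$. For every
$\varepsilon>0$, the set $X\setminus X^{\alg}$ contains $O(H^\varepsilon)$ points of
$\FF_q(t)^n$ of height at most $H$.
\end{thmintro}

Here subanalytic sets are projections of semi-analytic ones; see
Section~\ref{s:sub}. Theorem~\ref{count} is the version for families.

We recall what was known. The real prototype of Theorem~\ref{thm1} is due to Pila
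and Wilkie \cite{PW} and rests on the parametrizations of Yomdin and Gromov
\cite{Y}. Over $p$-adic fields, Cluckers and Halupczok \cite{CH}, refining
\cite{CCL1}, approximated definable functions together with their derivatives by
monomials. They deduced that a locally $1$-Lipschitz definable function is
piecewise $1$-Lipschitz. This principle underlies the $p$-adic parametrization and
counting theorems of Cluckers, Comte and Loeser \cite{CCL2}, which Cluckers, Forey
and Loeser \cite{CFL} extended to $\Fqt$ in large characteristic; see \cite{C} for
a survey. In a fixed positive characteristic the principle is false
(Example~\ref{ex1}). Binyamini and Kato \cite{BK} used Noether normalization to
prove a counting theorem for rigid analytic sets with no restriction on the
characteristic. Projections bring a further difficulty: the image of the
$\Fqt$-points under an inseparable map can be nowhere dense, although the rigid
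analytic image is a whole disc.

Our substitute for the preparation results of \cite{CH} is Theorem~\ref{prep}. It
is valid over any non-archimedean local field, with valuation ring $\cO$,
uniformizer $\pi$ and residue field $\FF_q$. Its pieces, which we call boxes, are
the images of $\cO^n$ under compositions of analytic automorphisms and coordinate
dilations. Here is its simplest consequence.

\begin{thmintro}\label{thm2}
For every $f\in\cO[x_1,\dots,x_n]$ and every $k\ge0$, the solutions in $\cO^n$ of
$f(x)\equiv0\bmod\pi^k$ form a disjoint union of at most $Cq^{\varepsilon k}$ boxes.
The constant $C$ depends only on $\cO$, $n$ and $\varepsilon>0$.
\end{thmintro}

Balls cannot replace boxes: the congruence $x_n\equiv0$ already needs $q^{(n-1)k}$
of them. Note also that $C$ does not depend on the degree of $f$.

As a further application, we prove for $f$ over $\FF_q$ that $|f|^{-s}$ is integrable
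on $\FF_q[[t]]^n$ for all $s$ below the log canonical threshold of $f$
(Corollary~\ref{lct}). This is the range that Igusa's method \cite{I} would give
if resolution of singularities were known. Integrability for some explicit $s>0$
was proved by Glazer and Hendel \cite{GH}, also for coefficients in $\Fqt$.

Our results are weaker than those of characteristic zero in one respect: the
number of charts grows with the precision. We obtain neither finite definable
parametrizations nor the rationality of Igusa's zeta function, and the constants
are not explicit.

The proof of Theorem~\ref{prep} uses a dichotomy. On a residue ball, either the
norm of $f$ drops sharply, or the rescaled series lies in a fixed compact set. In
the second case we enclose the singular locus of a nearby series in very thin
tubes and start again inside the tubes. Repeated dilation goes back to N\'eron and
to Igusa's stationary phase formula \cite{I}. A similar combination of
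compactness, covering and iteration was used for elliptic equations by Han, Hardt
and Lin \cite{HHL}. Projections are handled with the parametrized Weierstrass
preparation of Denef and van den Dries \cite{DvdD} and with coordinates relative
to a $p$-basis, which Anscombe \cite{A} used for existentially definable sets in
the algebraic case. The last step is the determinant method of Bombieri and Pila
\cite{BP}.

The next example explains why the route through Lipschitz continuity is closed.

\begin{exintro}\label{ex1}
Over $\Fqt$, of characteristic $p$, let $f(x,y)=(x/y)^p$ on the set $X$ given by
$y\ne0$ and $|x|\le|y|\le1$. Since $f(x,y)-f(x',y')=(x/y-x'/y')^p$, the function $f$
is locally $\varepsilon$-Lipschitz for every $\varepsilon>0$. Split $X$ into $N$ arbitrary
parts. For each $j$, two of the points $(t^{i+j},t^j)$, $0\le i\le N$, lie in the
same part. Their distance is at most $q^{-j}$, and their images are at distance at
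least $q^{-Np}$. So on some part, $f$ is not Lipschitz with any constant.
\end{exintro}

\section{Some general definitions}

Let $K$ be a non-archimedean local field of any characteristic, with $\cO$, $\pi$,
$q$ as above, and with $|x|=q^{-\ord x}$. Write $R_n=\cO\an{x_1,\dots,x_n}$ for the
ring of power series over $\cO$ whose coefficients tend to zero, and
$K\an{x}=R_n[1/\pi]$. Both rings are Noetherian. For $f\in R_n$ let $\ord f$ be the
least order of a coefficient; this defines the topology of $R_n$. Elements of $R_n$
are $1$-Lipschitz on $\cO^n$, and only $0$ vanishes on a nonempty open set.
Submanifolds are $K$-analytic and locally closed.

An \emph{automorphism} is a tuple $\theta\in R_n^n$ which has a compositional
inverse in $R_n^n$. By successive approximation, $\theta$ is an automorphism as soon
as it is an invertible affine map modulo $\pi$. A \emph{dilation} is a map
$u\mapsto(\pi^{a_1}u_1,\dots,\pi^{a_n}u_n)$ with integers $a_i\ge0$.

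\begin{defn}[Charts and boxes]
A \emph{chart} is a finite composition $\psi$ of automorphisms and dilations. Its
\emph{box} is the compact open set $\psi(\cO^n)$. A \emph{decomposition} is a finite
family of charts whose boxes partition $\cO^n$.
\end{defn}

Charts are injective. So a decomposition can be refined by composing any of its
charts with all the charts of another decomposition.

\begin{defn}[Prepared series]
A chart $\psi$ \emph{prepares} $f\in R_n$ if, for some nonzero $c\in\cO$,
\[
f\circ\psi\in c\,(1+\pi R_n)\qquad\text{or}\qquad f\circ\psi=c\,u_n .
\]
\end{defn}

\begin{defn}[Patches]
An \emph{$m$-patch} in $\cO^n$ is a set $\varphi(\cO^m)$ with $\varphi\in R_m^n$. A set
$X\subset\cO^n$ is \emph{$k$-covered} by a family of patches if each point of $X$ is
congruent modulo $\pi^k$ to a point of one of them.
\end{defn}

If $X$ is $k$-covered by $N$ $m$-patches, then so is $\Phi(X)$ for every tuple $\Phi$
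of elements of $R_n$.

\section{Subanalytic sets over $\Fqt$}\label{s:sub}

In this section $K=\Fqt$, $\pi=t$, and $p$ is the characteristic.

\begin{defn}[Subanalytic sets]
A set $X\subset\cO^n$ is \emph{subanalytic} if it is a finite union of sets
\begin{equation}\label{basic}
\{x\in\cO^n\mid\exists y\in\cO^N\colon F_1(x,y)=\dots=F_\nu(x,y)=0,\ F_0(x,y)\ne0\}
\end{equation}
with $F_j\in R_{n+N}$. It has \emph{dimension at most $m$} if it is contained in a
countable union of submanifolds of dimension at most $m$.
\end{defn}

Conditions such as $|f|\le|g|$, $|f|<|g|$ or ``$f$ is an $\ell$th power'' can be
written in this way. Over a $p$-adic field the same definition gives the usual
subanalytic sets \cite{DvdD}. We make no claim about closure under complements.
For $X\subset\cO^l\times\cO^n$ and $a\in\cO^l$ we write $X_a$ for the fiber.

\begin{defn}[Algebraic part]
A \emph{Nash arc} is a set $\gamma(\cO)$, where $\gamma\in\cO\an{u}^n$ is a non-constant
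tuple of series in one variable which are algebraic over $K(u)$. We write $X^{\alg}$
for the union of the Nash arcs contained in $X$.
\end{defn}

The map $\gamma$ has to be allowed to be inseparable. Indeed, the set of $p$th powers
in $\cO$ is subanalytic, has empty interior, and contains many rational points.

A \emph{rational point} is an element $x$ of $\FF_q(t)^n$. Its \emph{height} is $q^h$,
where $h$ is least such that $x=(b_1/b_0,\dots,b_n/b_0)$ with $b_i\in\FF_q[t]$ of
degree at most $h$. The letter $H$ always denotes a power of $q$.

Every $x\in K$ has a unique expression $x=\sum_{0\le i<p}t^i\lambda_i(x)^p$, and
\begin{equation}\label{ordlambda}
\ord x=\min_i\,(i+p\ord\lambda_i(x)).
\end{equation}
For $x\in\cO^n$ let $x^{(e)}\in\cO^{np^e}$ be obtained by applying all $e$-fold
compositions of the $\lambda_i$ to the coordinates. The map $x\mapsto x^{(e)}$ is a
bijection, and its inverse $\Lambda_e$ is a polynomial map over $\FF_p[t]$. Since
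$\lambda_i(b/b_0)=\lambda_i(bb_0^{p-1})/b_0$, it sends rational points to rational
points and does not increase the height.

\section{The main results}

The first two statements hold over every non-archimedean local field $K$.

\begin{thm}[Preparation Theorem]\label{prep}
For $n\ge1$ and $\varepsilon>0$ there is $C=C(K,n,\varepsilon)$ with the following property.
For every $f\in R_n$ and $k\ge0$ there is a decomposition into at most
$Cq^{\varepsilon k}$ charts $\psi$, each of which either prepares $f$ or satisfies
\[
f\circ\psi\in\pi^kR_n\quad\text{and}\quad(\partial_if)\circ\psi\in\pi^kR_n
\quad\text{for } i=1,\dots,n .
\]
\end{thm}

\begin{cor}[Congruences]\label{cong}
For $f_1,\dots,f_r\in R_n$ and $k\ge0$, the set of solutions in $\cO^n$ of
$f_1\equiv\dots\equiv f_r\equiv0\bmod\pi^k$ is the disjoint union of the boxes of at
most $C(K,n,r,\varepsilon)\,q^{\varepsilon k}$ charts $\psi$, each of which satisfies
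$f_j\circ\psi\in\pi^kR_n$ for all $j$.
\end{cor}

This contains Theorem~\ref{thm2}. In the remaining statements $K=\Fqt$, with $q$
arbitrary.

\begin{thm}[Parametrization]\label{param}
Let $X\subset\cO^l\times\cO^n$ be subanalytic, with all fibers $X_a$ of dimension at
most $m$, and let $\varepsilon>0$. There is $C$ such that, for all $a$ and all $k\ge1$,
the set $X_a$ is $k$-covered by at most $Cq^{\varepsilon k}$ $m$-patches.
\end{thm}

\begin{thm}[Counting]\label{count}
Let $X\subset\cO^l\times\cO^n$ be subanalytic and let $\varepsilon>0$. There is $C$ such
that, for all $a$ and $H$, the set $X_a\setminus(X_a)^{\alg}$ contains at most
$CH^\varepsilon$ rational points of height at most $H$.
\end{thm}

A Nash arc can be shrunk around any of its points. So the same bound holds for
every relatively open subset of $X_a$. In particular the theorem also applies to
Boolean combinations of compact subanalytic sets.

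For $f_1,\dots,f_r\in R_n$ and $k\ge1$, let $J_k$ be the algebraic set over $\FF_q$, in
the $nk$ coefficients of $x\bmod t^k$, which is defined by
$f_1(x)\equiv\dots\equiv f_r(x)\equiv0\bmod t^k$. For polynomials over $\FF_q$ this is
a jet scheme. B\'ezout's theorem bounds $\#J_k(\FF_q)/q^{\dim J_k}$ only by an
exponential in $k$, whose base depends on the degrees.

\begin{thm}[Points on jet schemes]\label{jets}
One has $\#J_k(\FF_q)\le Cq^{\dim J_k+\varepsilon k}$, where $C$ depends only on $q$, $n$,
$r$ and $\varepsilon>0$.
\end{thm}

Let $f\in\FF_q[x_1,\dots,x_n]$ be non-constant. Its log canonical threshold $\lct(f)$
is the infimum of $A_E/\ord_E(f)$. Here $E$ runs over the prime divisors on normal
varieties with a birational morphism to affine space over $\overline{\FF}_q$, and
$A_E-1$ is the order of the Jacobian along $E$.

\begin{cor}[Integrability]\label{lct}
The integral of $|f|^{-s}$ over $\FF_q[[t]]^n$ is finite for all $s<\lct(f)$. For
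every $s>\lct(f)$, the integral over $\FF_{q^j}[[t]]^n$ is infinite for some $j$.
\end{cor}

\section{Proofs of the main results}

We begin with the Preparation Theorem, so $K$ is arbitrary. For a chart $\psi$ let
$\omega(\psi)$ be the least $\omega\ge0$ such that $\pi^\omega(D\psi)^{-1}$ has entries in
$R_n$. It equals $0$ for an automorphism and $\max a_i$ for a dilation, and it is
subadditive under composition. For nonzero $f\in R_n$ put
\[
\gain(f,\psi)=\ord(f\circ\psi)-\ord f-\omega(\psi).
\]
This does not change when $f$ is multiplied by a nonzero constant, and
\begin{equation}\label{super}
\gain(f,\psi\circ\psi')\ge\gain(f,\psi)+\gain(f\circ\psi,\psi').
\end{equation}
By the chain rule, $\gain(f,\psi)\ge k$ implies that $f\circ\psi$ and all
$(\partial_if)\circ\psi$ lie in $\pi^kR_n$.

\begin{lem}\label{strat}
Let $Z\subset\cO^n$ be the common zero set of some elements of $R_n$. There are closed
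sets $Z=Z_0\supset\dots\supset Z_s=\emptyset$ such that each $Z_i\setminus Z_{i+1}$ is a
submanifold, possibly of non-constant dimension.
\end{lem}

\begin{proof}
Suppose $Z\ne\emptyset$, and let $I\subset K\an{x}$ be the ideal of all series vanishing
on $Z$. The ring $K\an{x}/I$ is reduced, and affinoid algebras are excellent
\cite{Ki}. So its non-regular locus is closed, with ideal $J\supsetneq I$. Let $Z_1$
be the zero set of $J$ in $\cO^n$. At $z\in Z\setminus Z_1$, the local rings of
$K\an{x}$ and $K\an{x}/I$ are both regular with residue field $K$. Hence $I$ is
generated at $z$ by series with independent differentials, and $Z$ is a submanifold
near $z$. Repeat with $Z_1$. The process stops because $K\an{x}$ is Noetherian.
\end{proof}

\begin{lem}\label{local}
Let $h_0\in R_n$ be nonzero and let $\varepsilon,\eta>0$. There are integers
$M\ge L\ge0$ and $g_1,\dots,g_L\ge1$ with $\sum_iq^{-\varepsilon g_i}\le\eta$ such that the
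following holds for all $h$ in a neighbourhood of $h_0$. There is a decomposition
$\psi_1,\dots,\psi_M$ such that $\gain(h,\psi_i)\ge g_i+1$ for $i\le L$, and $\psi_i$
prepares $h$ for $i>L$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{strat} to the set $Z$ where $h_0$ and all $\partial_ih_0$ vanish. By
descending induction we construct finite disjoint unions of boxes $U_i\supset Z_i$,
starting with $U_s=\emptyset$.

Suppose $U_{i+1}$ is given. Let $z$ be a point of the compact set
$Z_i\setminus U_{i+1}$. Near $z$, the set $Z_i$ is a submanifold of some dimension $j$,
and $j<n$ because $h_0\neq0$. After an affine automorphism, $z=0$ and $Z_i$ is
locally a graph $u''=\sigma(u')$, where $u'\in K^j$, $\sigma(0)=0$ and $D\sigma(0)=0$. For
large $b$, the tuple $\sigma_b(u')=\pi^{-b}\sigma(\pi^bu')$ has entries in $R_j$, and
\[
\chi(u',u'')=\pi^b\,(u',\,u''+\sigma_b(u'))
\]
is a chart. Its box is a ball around $z$ which is disjoint from $U_{i+1}$ and meets
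$Z_i$ in $\chi(\cO^j\times\{0\})$. Finitely many such balls cover
$Z_i\setminus U_{i+1}$, and we may take them disjoint.

For each of these charts put $\psi(u',u'')=\chi(u',\pi^Nu'')$, and let $U_i$ be the
union of $U_{i+1}$ and the boxes of the $\psi$. The series $h_0\circ\chi$ vanishes on
$\cO^j\times\{0\}$ together with its first derivatives. So each of its monomials has
degree at least $2$ in $u''$, and
\[
\gain(h_0,\psi)\ge2N-\ord h_0-\omega(\chi)-N .
\]
The number of these charts does not depend on $N$. Choose $N$ so large that the
integers $g=\gain(h_0,\psi)-1$ are positive and the sum of the $q^{-\varepsilon g}$ over
the charts of this stage is at most $\eta/s$. The charts of all stages are
$\psi_1,\dots,\psi_L$. Their gains do not change when $h_0$ is replaced by a
sufficiently close $h$.

The compact open set $\cO^n\setminus U_0$ is disjoint from $Z$. For each of its points
$z$ and all large $b$ we have
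\[
h_0(z+\pi^bu)=c\,(\ell(u)+\pi\rho(u)),\qquad c\ne0,\quad\rho\in R_n,
\]
where $\ell=1$ if $h_0(z)\ne0$, and otherwise $\ell$ is a linear form with a unit
coefficient. Partition $\cO^n\setminus U_0$ into finitely many such balls. For $h$
close to $h_0$ the same formulas hold, with other series $\rho$. If $\ell=1$, the chart
$z+\pi^bu$ prepares $h$. Otherwise $\ell+\pi\rho$ is the last coordinate of an
automorphism $\theta$, and the chart $z+\pi^b\theta^{-1}(u)$ prepares $h$.
\end{proof}

The unit sphere of $R_n$ is not compact. The next lemma is nevertheless uniform in
$f$.

\begin{lem}\label{step}
For $\varepsilon>0$ there is $C_0$ such that every nonzero $f\in R_n$ has a decomposition
into at most $C_0$ charts with the following property. To each chart $\psi$ which
does not prepare $f$ one can assign an integer $g_\psi$ so that
\[
1\le g_\psi\le C_0,\qquad g_\psi\le\gain(f,\psi),\qquad
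\sum_\psi q^{-\varepsilon g_\psi}\le\tfrac12 .
\]
\end{lem}

\begin{proof}
Put $\eta=q^{-n}/2$ and choose an integer $r\ge1$ with $q^{-\varepsilon r}\le\eta$. The set
\[
\mathcal K=\Big\{h=\sum h_\alpha u^\alpha\in R_n\ \Big|\ \ord h=0,\
\ord h_\alpha\ge|\alpha|-r\text{ for all }\alpha\Big\}
\]
is closed, and it is finite modulo each power of $\pi$. So it is compact. Fix a
finite cover of $\mathcal K$ by neighbourhoods as in Lemma~\ref{local}.

We may assume $\ord f=0$. Start from a decomposition into $q^n$ charts
$\chi(u)=z+\pi u$. If $\ord(f\circ\chi)>r$, then $\gain(f,\chi)\ge r$, and we keep $\chi$,
with $g_\chi=r$. Suppose that $\ord(f\circ\chi)\le r$. The coefficient of $u^\alpha$ in
$f\circ\chi$ is divisible by $\pi^{|\alpha|}$, so a constant multiple $h$ of $f\circ\chi$
lies in $\mathcal K$. Replace $\chi$ by the charts $\chi\circ\psi_i$, where the $\psi_i$ come
from a member of our cover that contains $h$. Since $\gain(f,\chi)\ge-1$, formula
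\eqref{super} gives $\gain(f,\chi\circ\psi_i)\ge g_i$ for $i\le L$. The other charts
prepare $f$. In both cases $\chi$ contributes at most $\eta$ to the sum. The bound $C_0$
exists because the cover is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{prep}]
The case $f=0$ is trivial. Put $C=\max(2C_0,q^{\varepsilon C_0})$. We show by induction on
$k\ge-C_0$ that every nonzero $f$ has a decomposition into at most $Cq^{\varepsilon k}$
charts, each of which prepares $f$ or has gain at least $k$. For $k\le0$ take the
identity. For $k\ge1$ take the decomposition of Lemma~\ref{step}. Refine each chart
$\psi$ which does not prepare $f$ by the induction hypothesis for $f\circ\psi$ and
$k-g_\psi$. By \eqref{super} the resulting charts are as required. Their number is
at most
\[
C_0+\sum_\psi Cq^{\varepsilon(k-g_\psi)}\le C_0+\tfrac12Cq^{\varepsilon k}\le Cq^{\varepsilon k}.\qedhere
\]
\end{proof}

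\begin{proof}[Proof of Corollary~\ref{cong}]
Apply Theorem~\ref{prep} to $f_1$, with $\varepsilon/r$. Keep the charts for which
$f_1\circ\psi\in\pi^kR_n$. Any other chart prepares $f_1$ with $\ord c<k$. If
$f_1\circ\psi\in c(1+\pi R_n)$, its box contains no solution and we discard it. If
$f_1\circ\psi=cu_n$, we compose it with the dilation of $u_n$ by $\pi^{k-\ord c}$. This
settles $r=1$. Now repeat the argument with $f_2\circ\psi$ for each chart $\psi$
obtained, and so on.
\end{proof}

From here on, $K=\Fqt$.

\begin{proof}[Proof of Theorem~\ref{jets}]
Let $\psi$ be one of the charts of Corollary~\ref{cong}, and let $a(\psi)$ be the sum
of all exponents in its dilations. For any $j\ge1$ we can evaluate $\psi$ on
$\FF_{q^j}[[t]]^n$. Automorphisms are bijective isometries of this space, so they
preserve its normalized Haar measure. The image of $\psi$ therefore has measure
$q^{-ja(\psi)}$. It consists of solutions of the congruences, because the
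$f_i\circ\psi$ are divisible by $t^k$ as series. Hence
$\#J_k(\FF_{q^j})\ge q^{j(nk-a(\psi))}$ for all $j$, which forces
$\dim J_k\ge nk-a(\psi)$. It remains to note that
$\#J_k(\FF_q)=\sum_\psi q^{nk-a(\psi)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lct}]
Musta\c{t}\u{a}'s formula $\lct(f)=\inf_{k\ge1}(nk-\dim J_k)/k$ holds over perfect fields
of any characteristic, by Zhu \cite{Z}. By Theorem~\ref{jets}, the set where
$\ord f(x)\ge k$ thus has measure at most $Cq^{-k(\lct(f)-\varepsilon)}$. Summing over $k$
gives the first claim.

For the second, choose $E$ with $A_E<s\ord_E(f)$. Shrink the variety containing $E$
until it and $E$ are smooth, the morphism is an open immersion outside $E$, and $f$
and the Jacobian are units times powers of an equation $y$ of $E$. Choose $j$ such
that these data and a point of $E$ are defined over $\FF_{q^j}$. Changing variables on
the residue ball of this point bounds the integral from below by a positive
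multiple of $\int_{|y|<1}|y|^{A_E-1-s\ord_E(f)}\,dy=\infty$.
\end{proof}

We turn to parametrizations. Theorem~\ref{prep} describes a hypersurface where the
gradient is not too small. Where all derivatives are small, we shall extract a
$p$th root. Note that the monomials $t^ix^\beta$, with $0\le i<p$ and
$\beta\in\{0,\dots,p-1\}^n$, form a basis of $R_n$ over its subring of $p$th powers.

\begin{lem}\label{monic}
For $n\ge1$ and $d\ge0$ there is an integer $\kappa\ge1$ with the following property.
If $f\in R_{n-1}[x_n]$ is monic of degree $d$ and $k\ge1$, then the set
$\{x\in\cO^n\mid\ord f(x)\ge\kappa k\}$ is $k$-covered by at most
$C(q,n,d,\varepsilon)\,q^{\varepsilon k}$ $(n-1)$-patches, for every $\varepsilon>0$.
\end{lem}

\begin{proof}
First let $g\in R_n$ and $j\ge1$ be arbitrary, and consider the points $x$ with
\begin{equation}\label{hensel}
\ord g(x)\ge2j,\qquad\ord\partial_ig(x)<j\ \text{ for some }i.
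\end{equation}
By Hensel's lemma, such an $x$ is congruent modulo $t^j$ to a zero $\tilde x$ of $g$,
and $\ord\partial_ig(\tilde x)<j$. Apply Theorem~\ref{prep} to $g$ and $j$. The chart
whose box contains $\tilde x$ must satisfy $g\circ\psi=cu_n$, so
$\tilde x\in\psi(\cO^{n-1}\times\{0\})$. Hence the set \eqref{hensel} is $j$-covered by
$Cq^{\varepsilon j}$ $(n-1)$-patches.

We now use induction on $d$. For $d=0$ take $\kappa=1$; the set is empty. Let $d\ge1$,
and let $\kappa'$ be the constant for $\lfloor d/p\rfloor$. Put $J=n(p-1)$,
$k'=p\kappa'k$ and $\kappa=2^Jp\kappa'$. Take $x$ with $\ord f(x)\ge\kappa k$, and consider
the inequalities
\[
\ord\partial^\beta f(x)\ge2^{J-|\beta|}k',\qquad\beta\in\{0,\dots,p-1\}^n .
\]
The one for $\beta=0$ holds. If some of them fail, take a failing $\beta$ with $|\beta|$
minimal and write $\partial^\beta=\partial_i\partial^{\beta'}$. Then $x$ satisfies
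\eqref{hensel} for $g=\partial^{\beta'}f$ and $j=2^{J-|\beta|}k'$. There are at most $p^n$
such pairs $(g,j)$, and $k\le j\le\kappa k$. So the first paragraph, with
$\varepsilon/\kappa$, takes care of these points.

Suppose that all the inequalities hold. Write $f=\sum_\beta x^\beta f_\beta$ with
$f_\beta=\sum_it^if_{i\beta}^p$. All partial derivatives of the $f_\beta$ vanish. So
$\partial^\beta f$ is $\beta!\,f_\beta$ plus an $R_n$-linear combination of the $f_\gamma$ with
$|\gamma|>|\beta|$. Since $\beta!$ is a unit, descending induction gives
$\ord f_\beta(x)\ge k'$ for all $\beta$. By \eqref{ordlambda}, $\ord f_{0\beta}(x)\ge\kappa'k$.
For $\beta=(0,\dots,0,d-p\lfloor d/p\rfloor)$, the series $f_{0\beta}$ is a monic
polynomial in $x_n$ of degree $\lfloor d/p\rfloor$, and the induction hypothesis
applies to it.
\end{proof}

\begin{prop}\label{tower}
Let $0\le m\le M$. For $m<i\le M$ let $P_i\in R_{i-1}[w_i]$ be monic of degree at most
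$d$, and let $Z\subset\cO^M$ be the common zero set of the $P_i$. Let $\varepsilon>0$. There
are $C$ and $D$, depending only on $q$, $M$, $d$, $\varepsilon$, such that:
\begin{enumerate}
\item[(a)] for each $k\ge1$, the set $Z$ is $k$-covered by at most $Cq^{\varepsilon k}$
$m$-patches;
\item[(b)] if $m\ge1$ and $\Phi\in R_M^{m+1}$, then the rational points of height at most
$H$ in $\Phi(Z)$ lie on at most $CH^\varepsilon$ algebraic hypersurfaces of degree at most $D$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We use induction on $M$, the case $M=m$ being trivial. Let $\kappa$ be the constant
of Lemma~\ref{monic} for $m+1$ variables and the degree of $P_M$. By induction, the
zero set of $P_{m+1},\dots,P_{M-1}$ in $\cO^{M-1}$ is $\kappa k$-covered by
$O(q^{\varepsilon k/2})$ patches $\varphi(\cO^m)$. If $(w',w_M)\in Z$ and
$w'\equiv\varphi(u)\bmod t^{\kappa k}$, then $\ord P_M(\varphi(u),w_M)\ge\kappa k$. For each
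$\varphi$, Lemma~\ref{monic} $k$-covers these pairs $(u,w_M)$ by $O(q^{\varepsilon k/2})$
$m$-patches. Take their images under $(u,w_M)\mapsto(\varphi(u),w_M)$.

(b) Let $\mu$ be the number of monomials $x^\alpha$ of degree at most $D$ in $m+1$
variables. Let $\sigma$ be the least possible sum of the degrees of $\mu$ distinct
monomials in $m$ variables. As $D\to\infty$ we have $\mu\asymp D^{m+1}$ and
$\sigma\asymp\mu^{1+1/m}$. So we can fix $D$ with $\mu D/\sigma\le\varepsilon/(2m)$. Write
$H=q^h$, and put $k=\mu Dh+1$ and $b=\lfloor\varepsilon h/(2m)\rfloor+1$.

By (a), $\Phi(Z)$ is $k$-covered by $O(H^{\varepsilon/2})$ patches. Split the domain of each
into $q^{mb}\le q^mH^{\varepsilon/2}$ balls $u_0+t^b\cO^m$. Consider rational points
$x_1,\dots,x_\mu$ of height at most $H$ with $x_i\equiv\varphi(u_0+t^bu_i)\bmod t^k$, for
one patch and one ball, and let $\Delta=\det(x_i^\alpha)$. In the series
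$\varphi(u_0+t^bu)^\alpha$, the coefficient of $u^\beta$ is divisible by $t^{b|\beta|}$. When the
determinant is expanded multilinearly, only terms with $\mu$ distinct exponents $\beta$
survive. Hence $\ord\Delta\ge\min(k,b\sigma)>\mu Dh$. On the other hand, multiplying
$\Delta$ by the $D$th powers of the denominators of the $x_i$ gives a polynomial in $t$
of degree at most $\mu Dh$. So $\Delta=0$. The vectors $(x^\alpha)_\alpha$ of all the
rational points attached to this ball therefore span a proper subspace of $K^\mu$,
which means that these points lie on one hypersurface.
\end{proof}

It remains to relate subanalytic families to the sets of Proposition~\ref{tower}.
We use ultrapowers to avoid nested case distinctions. The rings introduced below
are of the kind used in \cite{DHM,CL}; we prove the properties that we need.

Let $S$ be a set with an ultrafilter, and let $\sK\supset\sO$ be the ultrapowers of $K$
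and $\cO$. An element $\xi$ of an ultrapower is represented by a family
$(\xi_s)_{s\in S}$, and ``almost all'' refers to the ultrafilter. The series in $R_n$
and the maps $\lambda_i$ act componentwise. The ring $\sO$ is a valuation ring, and
$\sO=\FF_q+t\,\sO$.

\begin{defn}[Closed subfields]
A subfield $A$ of $\sK$ containing $K$ is \emph{closed} if $A^\circ=A\cap\sO$ is stable
under all series in all $R_n$. It is \emph{$\lambda$-closed} if it is also stable under
the $\lambda_i$. For closed $A$ and variables $Y=(Y_1,\dots,Y_N)$, put
\[
A^\circ\an{Y}=\{G(a,Y)\mid l\ge0,\ G\in R_{l+N},\ a\in(A^\circ)^l\},\qquad
A\an{Y}=A\cdot A^\circ\an{Y}.
\]
These are subrings of the ultrapower of $K\an{Y}$. For $z\in\sO^N$, let $I(z/A)$ be the
prime ideal of all $f\in A\an{Y}$ with $f(z)=0$, and let $\dim(z/A)$ be the Krull
dimension of $A\an{Y}/I(z/A)$.
\end{defn}

We shall use the following observation from \cite{DvdD}. Every series
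$G=\sum_\alpha G_\alpha(V)Y^\alpha$ in $R_{l+N}$ can be written as a finite sum
\begin{equation}\label{finite}
G=\sum_{|\beta|<d}G_\beta(V)\,\big(Y^\beta+tE_\beta(V,Y)\big),\qquad E_\beta\in R_{l+N}.
\end{equation}
Indeed, finitely many $G_\beta$ generate the ideal of all the $G_\alpha$. Since
$G_\alpha\to0$, the Artin--Rees lemma lets us express $G_\alpha$ in these generators with
coefficients that tend to $0$.

\begin{lem}\label{noether}
Let $A$ be closed.
\begin{enumerate}
\item[(a)] An element of $A\an{Y}$ is zero if the coefficient of $Y^\alpha$ in it vanishes
for every $\alpha\in\mathbb N^N$.
\item[(b)] $A\an{Y}$ is a Noetherian domain of dimension $N$.
\item[(c)] Let $z\in\sO^N$ and $d=\dim(z/A)$. After a polynomial automorphism over
$\FF_p$, one has $I(z_1,\dots,z_d/A)=0$, and for each $i>d$ the ideal $I(z/A)$ contains a
monic polynomial of $A^\circ\an{Y_1,\dots,Y_{i-1}}[Y_i]$. The ring $A\an{Y}/I(z/A)$ is then
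a finite extension of $A\an{Y_1,\dots,Y_d}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{finite}. Let $f=G(a,Y)$ be nonzero, and let $c$ be a
coefficient $G_\beta(a)$ of least order among those occurring in \eqref{finite}. Write
$G_\beta(a)/c=r_\beta+tv_\beta$ with $r_\beta\in\FF_q$ and $v_\beta\in A^\circ$. Then
$f=cF(a,v,Y)$ for an integral restricted series $F$ whose reduction modulo $t$ is the
nonzero polynomial $\sum r_\beta Y^\beta$. After a suitable substitution
$Y_i\mapsto Y_i+Y_N^{e_i}$, $i<N$, this polynomial is monic in $Y_N$ up to a constant.
Weierstrass preparation for $F$ shows that $f$ is a unit times a monic polynomial of
$A^\circ\an{Y_1,\dots,Y_{N-1}}[Y_N]$. Division with remainder by such a monic polynomial
also holds in $A\an{Y}$: divide before substituting the parameters.

So the quotient of $A\an{Y}$ by a nonzero ideal is, after a change of coordinates, a
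finite module over $A\an{Y_1,\dots,Y_{N-1}}$. By induction, $A\an{Y}$ is Noetherian of
dimension at most $N$, and the primes $(Y_1,\dots,Y_i)$ give equality. For (c), if
$I(z/A)\ne0$, apply the first paragraph to a nonzero element of it, and continue with
$(z_1,\dots,z_{N-1})$. The process stops at some index $d$. Finiteness follows by
division, and then $d=\dim(z/A)$ by (b).
\end{proof}

For $G\in R_{l+N}$ and $l$-tuples of variables $V_0,\dots,V_{p-1}$ there is an identity
\begin{equation}\label{pbasis}
G\Big(\sum_it^iV_i^p,\,Y\Big)=\sum_{i,\beta}t^iY^\beta\,G_{i\beta}(V_0,\dots,V_{p-1},Y)^p
\end{equation}
with integral restricted series $G_{i\beta}$, where $i$ and the entries of $\beta$ range
from $0$ to $p-1$. This holds because the left side involves the $V_i$ only through
their $p$th powers.

\begin{lem}\label{jac}
Let $A$ be $\lambda$-closed, $z\in\sO^N$, $I=I(z/A)$ and $d=\dim(z/A)$.
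\begin{enumerate}
\item[(a)] There are $f_1,\dots,f_{N-d}\in I$ whose Jacobian matrix has rank $N-d$ at $z$
and which generate $I$ in the localization $A\an{Y}_I$.
\item[(b)] Let finitely many $g\in I$ be given. For almost all $s$ there is a
$d$-dimensional submanifold of $\cO^N$ through $z_s$ on which all the $g_s$ vanish.
\end{enumerate}
\end{lem}

\begin{proof}
Put $T=A\an{Y}$. By \eqref{pbasis} and $\lambda$-closedness, the monomials $t^iY^\beta$ span
$T$ over $T^p$. They are independent because they are so in $K\an{Y}$. This has two
consequences. First, the module $\Omega_T$ of absolute differentials is free on
$dt,dY_1,\dots,dY_N$, and the coefficient of $dY_j$ in $df$ is the usual partial
derivative. Second, $T$ is regular, by Kunz's theorem that a reduced Noetherian ring
with flat Frobenius is regular \cite{Ku}.

Let $L$ be the fraction field of $T/I$. By Lemma~\ref{noether}(c) it is finite over the
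fraction field of $A\an{Y_1,\dots,Y_d}$. Finite extensions preserve a finite degree of
imperfection, so $[L:L^p]=p^{d+1}$ and $\dim_L\Omega_L=d+1$. By the conormal sequence,
the $df$ with $f\in I$ span a subspace of dimension $N-d$ of $\Omega_T\otimes L$.
Evaluation at $z$ embeds $L$ in $\sK$, where $t$ is not a $p$th power. So $dt\ne0$ in
$\Omega_L$, and our subspace does not contain $dt$. It therefore projects injectively to
the span of the $dY_j$. This gives $f_1,\dots,f_{N-d}$ with the required rank.

These elements are independent in $IT_I/I^2T_I$. Since $T$ is regular, this space has
dimension $\dim T_I\le N-d$. Nakayama's lemma completes (a).

For (b), choose $E\notin I$ with $Eg\in(f_1,\dots,f_{N-d})$ for all the given $g$. For
almost all $s$, a neighbourhood of $z_s$ in the zero set of the $f_{i,s}$ is as required.
\end{proof}

\begin{defn}[Expansions]
Let $A$ be closed and $x\in\sO^n$. An \emph{expansion of $x$ over $A$} is a tuple
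$w=(x,v_1,\dots,v_j)$ of elements of $\sO$ such that, for each $i$,
\begin{equation}\label{exp}
Q_i(x,v_1,\dots,v_{i-1})\,v_i=Q'_i(x,v_1,\dots,v_{i-1}),\qquad Q_i(x,v_1,\dots,v_{i-1})\ne0,
\end{equation}
for some $Q_i,Q_i'\in A^\circ\an{W_1,\dots,W_{n+i-1}}$.
\end{defn}

\begin{lem}\label{gen}
Let $A$ be $\lambda$-closed and $x\in\sO^n$. Let $B_e$ be the closed field generated by $A$
and $x^{(e)}$. Any finitely many elements of $B_e^\circ$ are coordinates of an expansion
of $x^{(e)}$ over $A$. Moreover $B_e\subset B_{e+1}$, and $\bigcup_eB_e$ is $\lambda$-closed.
\end{lem}

\begin{proof}
Expansions can be concatenated. So the quotients $Q'(w)/Q(w)$, with $w$ an expansion
of $x^{(e)}$ and $Q,Q'$ series over $A^\circ$, form a field. Each of its elements in $\sO$
can be appended to an expansion. Hence this field is closed and equals $B_e$.

Clearly $B_e\subset B_{e+1}$. The field $\sum_it^iB_{e+1}^p$ contains $A$ and $x^{(e)}$, and
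it is closed by \eqref{ordlambda} and \eqref{pbasis}. So it contains $B_e$, that is,
$\lambda_i(B_e)\subset B_{e+1}$.
\end{proof}

In both of the remaining proofs we use the following remark. If $A$ is the
$\lambda$-closed field generated by a tuple $a$, then each element of $A$ has a
representative which is a function of $a_s$. Indeed, the elements with this property
form a $\lambda$-closed field.

\begin{proof}[Proof of Theorem~\ref{param}]
The subsets of $X$ which satisfy the conclusion, for the given $\varepsilon$ and some $C$,
are stable under subsets and finite unions. If $X$ is not one of them, there is an
ultrafilter on $S=X$ which contains none of them. The identity map of $S$ represents
a point $(a,x)\in\sO^{l+n}$. Almost all points of $S$ lie in the same one of the sets
\eqref{basic} that make up $X$. Choosing witnesses gives $y\in\sO^N$. Let $A$ be the
$\lambda$-closed field generated by $a$, and let $B=B_0$ be as in Lemma~\ref{gen}.

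Apply Lemma~\ref{noether}(c) to $y$ over $B$, and change the $y$-coordinates
accordingly. Put $r=\dim(y/B)$ and $y'=(y_1,\dots,y_r)$. Choose an expansion $w$ of $x$
over $A$ which contains the parameters of the monic equations for $y_{r+1},\dots,y_N$.
Apply Lemma~\ref{noether}(c) again, to $w$ over $A$. Put $d=\dim(w/A)$, and let $w'$
consist of the first $d$ of the new coordinates. It suffices to show that $d\le m$.
For then, for almost all $s$, the point $x_s$ lies in a fixed polynomial image of a set
as in Proposition~\ref{tower} which depends only on $a_s$. Part (a) of that
proposition then contradicts the choice of the ultrafilter.

We first check that $\dim(w,y/A)=d+r$. By the two systems of monic equations,
$A\an{W,Y}/I(w,y/A)$ is a finite module over $A\an{W',Y'}$. Suppose that
$F\in A\an{W',Y'}$ vanishes at $(w',y')$. Then $F(w',Y')\in I(y'/B)=0$. So the coefficients
of $F$ with respect to $Y'$ lie in $I(w'/A)=0$, and $F=0$ by Lemma~\ref{noether}(a). This
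proves the equality.

By Lemma~\ref{jac}(b), for almost all $s$ there is a manifold $M$ of dimension $d+r$
through $(w_s,y_s)$ on which the equations \eqref{basic} and \eqref{exp} and the monic
equations for $y$ hold. We shrink $M$ so that the inequations hold too. Then $x$ maps
$M$ into $X_{a_s}$. Submanifolds are $\sigma$-compact, so by Baire's theorem a
neighbourhood of some $\zeta\in M$ is mapped into a submanifold of dimension at most $m$.

In the ring of analytic germs on $M$ at $\zeta$, the ideal
$\mathfrak a=(x-x(\zeta),\,y'-y'(\zeta))$ can therefore be generated by $m+r$ elements.
By \eqref{exp}, all coordinates of $w$ are constant modulo $\mathfrak a$. Modulo any prime
containing $\mathfrak a$, the monic equations show in turn that $y_{r+1},\dots,y_N$ are
constant as well. So the only prime containing $\mathfrak a$ is the maximal ideal.
Krull's height theorem gives $d+r\le m+r$.
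\end{proof}

The last lemma is a weak form of quantifier elimination. It says that, in the
coordinates $x^{(e)}$, an existential condition is open on a set defined by analytic
equations and division.

\begin{lem}\label{elim}
Let $X\subset\cO^l\times\cO^n$ be subanalytic, and let $(a,x)\in\sO^{l+n}$ satisfy
$(a_s,x_s)\in X$ for almost all $s$. Let $A$ be a $\lambda$-closed field containing $a$.
There are $e\ge0$, an expansion $w$ of $x^{(e)}$ over $A$, and a finite set
$\mathcal G\subset I(w/A)$ such that the following holds for almost all $s$. If a tuple
$\tilde w$ over $\cO$ is sufficiently close to $w_s$ and $g_s(\tilde w)=0$ for all
$g\in\mathcal G$, then $\Lambda_e$ sends the first $np^e$ coordinates of $\tilde w$ into
$X_{a_s}$.
\end{lem}

\begin{proof}
As above, choose $y\in\sO^N$ with $F_j(a,x,y)=0$ for $j\ge1$ and $F_0(a,x,y)\ne0$, for one
of the sets \eqref{basic} that make up $X$. The field $B=\bigcup_eB_e$ is
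$\lambda$-closed. So Lemma~\ref{jac}(a) gives $f_1,\dots,f_c\in I(y/B)$, with Jacobian of
rank $c$ at $y$, and identities
\[
E(Y)\,F_j(a,x,Y)=\sum_ih_{ji}(Y)f_i(Y)\qquad(j\ge1),
\]
where $E(y)\ne0$. After scaling, $E$, the $f_i$ and the $h_{ji}$ lie in $B^\circ\an{Y}$. By
Lemma~\ref{gen}, their parameters are coordinates of an expansion $w$ of some $x^{(e)}$.
So we may regard them as series in $A^\circ\an{W,Y}$ evaluated at $W=w$. The same goes
for the $F_j$, since $x=\Lambda_e(x^{(e)})$.

The series $G_j=EF_j-\sum_ih_{ji}f_i\in A^\circ\an{W,Y}$ satisfy $G_j(w,Y)=0$. So their
coefficients with respect to $Y$ lie in $I(w/A)$. By \eqref{finite}, the $G_j$ lie in
the ideal generated by a finite set $\mathcal G$ of these coefficients.

Now argue for almost all $s$. If $\tilde w$ is close to $w_s$, the implicit function
theorem gives $\tilde y$ close to $y_s$ with $f_{i,s}(\tilde w,\tilde y)=0$ for all $i$.
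By continuity, $E_s$ and $F_{0,s}$ are nonzero at $(\tilde w,\tilde y)$. If the $g_s$ vanish
at $\tilde w$, then the $G_{j,s}$ vanish at $(\tilde w,\tilde y)$, and hence so do the
$F_{j,s}$ for $j\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Let $S$ be the set of triples $s=(a_s,H_s,x_s)$ such that $x_s$ is a rational point of
height at most $H_s$ in $X_{a_s}\setminus(X_{a_s})^{\alg}$. Call a subset of $S$
\emph{small} if, for some $C$, it has at most $CH^\varepsilon$ elements above each pair
$(a,H)$. Suppose that $S$ is not small, and choose an ultrafilter which contains no
small set. Apply Lemma~\ref{elim} to the resulting point $(a,x)$ and to the
$\lambda$-closed field generated by $a$. This fixes $e$, $w$ and $\mathcal G$ for the rest
of the proof. Put $\xi=x^{(e)}$, $n'=np^e$ and $\varepsilon'=\varepsilon/n'$. Each $\xi_s$ is a
rational point of height at most $H_s$.

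Consider integers $0\le j\le n'$ and finite tuples $c$ of functions $S\to K$ with the
following two properties.
\begin{enumerate}
\item[(i)] Above each pair $(a,H)$, the tuple $c$ takes $O(H^{j\varepsilon'})$ values,
uniformly in the pair.
\item[(ii)] Let $A$ be the $\lambda$-closed field generated by $a$ and $c$. The
transcendence degree $\tau$ of $A(\xi)$ over $A$ is at most $n'-j$.
\end{enumerate}
They hold for $j=0$ and the empty tuple. Take $j$ maximal, and put $m=\dim(w/A)$. We
reach a contradiction in each of three cases.

\emph{Case $\tau=0$.} Each coordinate of $\xi$ is a root of a monic polynomial over $A$. So
for almost all $s$, the point $\xi_s$ lies in a set of bounded size determined by
$(a_s,c_s)$. By (i), the ultrafilter contains a small set.

\emph{Case $m<\tau$.} Here $m\ge1$, since otherwise $w$ would be algebraic over $A$ by
Lemma~\ref{noether}(c). Choose a subtuple $\xi'$ of $m+1$ coordinates of $\xi$ which are
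algebraically independent over $A$. By Lemma~\ref{noether}(c), for almost all $s$ the
point $\xi'_s$ lies in a set $\Phi(Z)$ as in Proposition~\ref{tower}(b). Here $\Phi$ and the
degrees are fixed, and $Z$ depends only on $(a_s,c_s)$. So $\xi'_s$ is a zero of one of
$O(H_s^{\varepsilon'})$ nonzero polynomials of bounded degree, from a list determined by
$(a_s,c_s,H_s)$. Let $c'_s$ be the coefficient vector of such a polynomial, and put
$c'_s=0$ for the exceptional $s$. Then $\xi'$ is algebraically dependent over $A(c')$. So
$(c,c')$ satisfies (i) and (ii) for $j+1$, contrary to the maximality of $j$.

\emph{Case $m\ge\tau\ge1$.} The element $t$ is a $p$-basis of both $A$ and $\sK$, so $A(\xi)$
is separable over $A$. Hence there are $n'-\tau$ polynomials over $A$ which vanish at $\xi$
and have independent gradients there. For almost all $s$ they define, near $\xi_s$, a
manifold $V_s$ of dimension $\tau$.

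Apply Lemma~\ref{jac}(b) to $w$ over $A$, with these polynomials, the set $\mathcal G$ and
the equations \eqref{exp}. For almost all $s$ we obtain a manifold $M_s$ of dimension $m$
through $w_s$. By \eqref{exp}, near $w_s$ all coordinates on $M_s$ are analytic functions of
the first $n'$. So the projection $M_s\to V_s$ is an immersion at $w_s$. As $m\ge\tau$, it
is a local isomorphism. Lemma~\ref{elim} now shows that $\Lambda_e$ maps a neighbourhood
of $\xi_s$ in $V_s$ into $X_{a_s}$.

This neighbourhood contains a Nash arc through $\xi_s$. Indeed, $V_s$ is locally a graph
over $\tau\ge1$ of the coordinates. Move one of them by $t^bu$, with $b$ large, and keep
the other $\tau-1$ fixed. The remaining coordinates form a non-singular solution of a
square polynomial system over $K(u)$, so they are algebraic over $K(u)$. Since
$\Lambda_e$ is polynomial and injective on $\cO^{n'}$, the image of this arc is a Nash arc
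in $X_{a_s}$ through $x_s$. This contradicts the definition of $S$.
\end{proof}

\end{document}
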